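# Measure rigidity and arithmeticity for geodesic planes in hyperbolic 3-manifolds of infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary Kleinian group, we show that an ergodic invariant Radon measure on the space of circles is atomic or a restriction of Haar measure, provided almost every circle contains three radial limit points. For every acylindrical hyperbolic 3-manifold with finitely generated fundamental group, we classify the invariant measures and closures of geodesic planes in the interior of the convex core. We also prove that closed planes equidistribute, and that infinitely many closed planes force the manifold to cover an arithmetic orbifold.

## 1. Results

Let $G=\mathrm{SO}(3,1)^\circ$ and $H=\mathrm{SO}(2,1)^\circ$. Let $\mathcal C=G/H$ be the space of oriented circles in $S^2$, with its invariant measure $\mathrm{vol}$. Let $\Gamma<G$ be discrete, with limit set $\Lambda$. Orbits and invariant Radon measures for $\Gamma$ on $\mathcal C$ correspond to those for $H$ on the frame bundle of $M=\Gamma\backslash\mathbb H^3$.

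For $\Gamma$ Zariski dense, let $\mathcal C^*$ be the set of circles having points of $\Lambda$ on both sides. These bound the planes that meet the interior of the convex hull of $\Lambda$, so $\mathcal C^*$ is open and connected.

We call $\Gamma$ *acylindrical* if it is torsion-free, finitely generated and Zariski dense, and a compact core of $M$ has incompressible boundary and only boundary-parallel essential cylinders. This is the definition of Benoist and Oh [BO] without geometric finiteness. Cusps and degenerate ends are allowed.

### Previous results

For lattices, invariant measures and orbit closures were classified by Ratner [R], and orbit closures independently by Shah [Sh]. Closed orbits equidistribute by Mozes–Shah [MS]. Infinitely many closed orbits force arithmeticity, by Margulis–Mohammadi [MM] and Bader–Fisher–Miller–Stover [BFMS]. In infinite volume the best results are the following.

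* McMullen–Mohammadi–Oh [MMO] proved that orbits in $\mathcal C^*$ are closed or dense for convex cocompact acylindrical groups. Benoist–Oh [BO] extended this to geometrically finite ones. Mj [Mj] treated minimal invariant sets for manifolds with incompressible core, no cusps and only degenerate ends.
* Miller [Mi] recently proved measure classification, equidistribution and arithmeticity, in all dimensions, for convex cocompact manifolds whose convex core has *totally geodesic boundary*. This answered a question of Oh [Oh]. Such manifolds form a countable family, with one member in each convex cocompact acylindrical deformation space. The proof uses the geodesic boundary, both to apply Ratner's theorem and to know that the trace field is a number field.

### New results

**Theorem A.** *Let $\Gamma<G$ be any discrete subgroup and $\mu$ an ergodic $\Gamma$-invariant Radon measure on $\mathcal C$. Suppose $\mu$-almost every circle contains at least three radial limit points. Then, up to a scalar, $\mu$ is the counting measure on a closed orbit or the restriction of $\mathrm{vol}$ to an invariant Borel set.*

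Three is optimal. For a cocompact Fuchsian group, every geodesic current gives an invariant measure on the circles orthogonal to $\Lambda$.

**Theorem B.** *Let $\Gamma$ be acylindrical.*

1. *Up to scalars, the ergodic invariant Radon measures on $\mathcal C^*$ are exactly $\mathrm{vol}|_{\mathcal C^*}$ and the counting measures on orbits closed in $\mathcal C^*$.*
2. *Every orbit in $\mathcal C^*$ is closed or dense in $\mathcal C^*$.*
3. *The counting measures on any sequence of distinct closed orbits, suitably normalized, converge vaguely to $\mathrm{vol}|_{\mathcal C^*}$.*
4. *There are infinitely many closed orbits in $\mathcal C^*$ if and only if there is at least one and $\Gamma$ lies in an arithmetic lattice. In that case $\Gamma$ is geometrically finite.*

In particular, with countably many exceptions, an acylindrical manifold has only finitely many closed planes in the interior of its convex core. Parts (1), (3) and (4) are new outside lattices and Miller's class. Part (2) is new for geometrically infinite groups.

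**Corollary C.** *Let $\Gamma$ be geometrically finite and Zariski dense, and suppose $S^2\setminus\Lambda$ is nonempty and its components are round discs. (The Apollonian group is an example.) Up to scalars, every ergodic invariant Radon measure on $\mathcal C$ concentrated on $\mathcal C^*$ is $\mathrm{vol}|_{\mathcal C^*}$ or the counting measure on a closed orbit.*

We do not treat measures invariant only under a unipotent subgroup.

**Method.** An invariant measure, multiplied by a bump function, is stationary for a reversible random walk on circles. A drift argument, modelled on those of Ratner and Benoist–Quint [BQ], shows that it satisfies a first-order elliptic system. A theorem of De Philippis and Rindler then gives absolute continuity, and a similar system gives ergodicity of $\mathrm{vol}$.

## 2. A reversible walk on circles

Equip $\mathbb R^4$ with the Lorentz form $\langle\,,\rangle$ of signature $(3,1)$ and the Euclidean norm $|\cdot|$. Put $o=(0,0,0,1)\in\mathbb H^3$. Identify $\mathcal C$ with $\{c:\langle c,c\rangle=1\}$. The vector $c$ determines the plane $P_c=c^\perp\cap\mathbb H^3$ and its boundary circle $\partial c$. Identify $S^2$ with the future null vectors of norm one, so that $|\langle\xi,\eta\rangle|=|\xi-\eta|^2/2$.

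We have $\|g\|=\|g^{-1}\|=e^{d(o,go)}$. The Cartan decomposition gives $\xi_g,\xi'_g\in S^2$, where $\xi_g$ is the direction of $g^{-1}o$ seen from $o$, such that for all $w\in\mathbb R^4$
$$\big|gw+\|g\|\langle w,\xi_g\rangle\xi_g'\big|\le|w|,\qquad |gw|\ge\|g\|\,|\langle w,\xi_g\rangle|.\tag{1}$$

Let $\mu$ be an invariant Radon measure on an open invariant set $\mathcal O\subset\mathcal C$. Choose $\varphi\in C_c^\infty(\mathcal O)$ with $0\le\varphi\le1$, and a finite symmetric set $S\subset\Gamma$ containing $1$. Let $b\ge2$ bound $\|s\|$ on $S$. Put
$$p(c,s)=\varphi(sc)/|S|\quad(s\ne1),\qquad p(c,1)=1-\sum_{s\neq1}p(c,s).$$
The *walk from $c$* is the random word $\omega=(s_1,s_2,\dots)$ in which $s_{n+1}$ has conditional law $p(\gamma_nc,\cdot)$, where $\gamma_n=s_n\cdots s_1$. Write $\mathbf P_c$ and $\mathbf E_c$ for its law and expectation.

The positions $c_n=\gamma_nc$ stay in $\{\varphi>0\}$ if they start there. Since
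$$\varphi(c)p(c,s)=\varphi(sc)p(sc,s^{-1}),$$
the finite measure $\varphi\mu$ is reversible, hence stationary.

To *couple* two walks means to choose, at each step, the same letter with the greatest possible probability. From positions $c,c'$ the letters then differ with probability at most $C_0|c-c'|$, for a constant $C_0$.

The speed $\lambda=\lim\frac1n\log\|\gamma_n\|$ is shift-invariant. It is therefore a function of $c$, constant along the walk. Let $\mathcal N=\{\varphi>0,\ \lambda>0\}$.

Call $\mu$ *elementary* if there is a measurable $\Gamma$-equivariant family of probability measures $\eta_c$ on the circles $\partial c$.

**Lemma 2.1.** *If $\mu$ is not elementary, then $\mu(\mathcal N)>0$ for some $\varphi$ and $S$.*

*Proof.* Suppose $\lambda=0$ almost everywhere. Take an invariant measure on the bundle of circles over the two-sided stationary walk. Since all Lyapunov exponents vanish, Ledrappier's invariance principle [L] says that its fibre measures depend only on the future, and also only on the past. By the Markov property they depend only on the current position. Thus $s\eta_c=\eta_{sc}$ whenever $s\in S$ and $\varphi(c)\varphi(sc)>0$.

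If this happens for all $\varphi$ and $S$, let them exhaust $\mathcal O$ and $\Gamma$. A vague limit of the measures $d\mu(c)\,d\eta_c$ shows that $\mu$ is elementary. ∎

Until the end of §3, assume $\mu(\mathcal N)>0$, and let $\mu_0$ be $\varphi\mu|_{\mathcal N}$ normalized to mass one. By Oseledets' theorem, almost surely
$$\xi_{\gamma_n}\to\xi(\omega),\qquad\tfrac1n\log|\gamma_n\xi(\omega)|\to-\lambda .$$
Since $\gamma_nc$ is bounded, (1) gives $\xi(\omega)\in\partial c$. Let $\nu_c$ be the law of $\xi(\omega)$ under $\mathbf P_c$.

**Lemma 2.2.** *For $\mu_0$-almost every $c$, the measure $\nu_c$ has no atoms.*

*Proof.* Let $a(c)$ be the largest mass of an atom. From $\nu_c=\sum_s p(c,s)s^{-1}\nu_{sc}$ we get $a(c)\le\mathbf E_ca(c_1)$. By stationarity, $a$ is constant along the walk. So if $\xi$ is a heaviest atom of $\nu_c$, then $\nu_{c_n}(\gamma_n\xi)=a(c)$ for all $n$. Lévy's zero–one law gives $a\in\{0,1\}$.

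On $\{a=1\}$ we have $\xi(\omega)=\xi(c)$. The function $\log|s\xi(c)|$ changes sign under $(c,s)\mapsto(sc,s^{-1})$, so it has mean zero there by reversibility. Its Birkhoff averages tend to $-\lambda<0$. Hence $\{a=1\}$ is null. ∎

Let $\mathcal V_c=\{w\neq0:|\langle w,c\rangle|\le|w|/(2|c|)\}$. This cone contains $c^\perp\setminus0$ but not $c$. It also contains every sufficiently small $w\ne0$ with $c+w\in\mathcal C$, since then $\langle w,c\rangle=-\langle w,w\rangle/2$.

**Lemma 2.3.** *For $\mu_0$-almost every $c$,*
$$q_\delta(c):=\sup_{w\in\mathcal V_c}\mathbf P_c\big(|\gamma_nw|<\delta\|\gamma_n\||w|\text{ for some }n\big)\longrightarrow0\quad\text{as }\delta\to0.$$

*Proof.* Otherwise there are $\delta_j\to0$ and unit vectors $w_j\to w$ in $\mathcal V_c$ such that, with positive probability, the inequality holds for infinitely many $j$, at times $n_j$. Necessarily $n_j\to\infty$. By (1), $\langle w,\xi(\omega)\rangle=0$. But $w^\perp$ meets $\partial c$ in at most two points, contradicting Lemma 2.2. ∎

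Let $\mu_{c,r}$ be the normalized restriction of $\mu$ to the Euclidean ball $B(c,r)$. The next lemma supplies nearby points at a controlled distance. A related small-scale argument occurs in [Mi].

**Lemma 2.4.** *If $\mu$ has no atoms and $\mu_0(A)>0$, then*
$$\limsup_{r\to0}\int_A\mu_{c,r}\{c':|c'-c|\ge r/2\}\,d\mu_0(c)>0.$$

*Proof.* Take $A\subset\mathcal N$. If the assertion fails, then for every $K>1$ the ratio $\mu B(c,r/K)/\mu B(c,Kr)$ tends to $1$ in measure on $A$. Elements of $\Gamma$ are bi-Lipschitz and preserve $\mu$. So we may replace $A$ by $\Gamma A\cap\mathcal N$, and for each $\gamma$ we have $\|\gamma\mu_{c,r}-\mu_{\gamma c,r}\|\to0$ in measure on $A$. Put
$$h_r(c,\gamma)=\int\log\frac{|\gamma(c'-c)|}{|c'-c|}\,d\mu_{c,r}(c').$$
Then $h_r(c,\gamma)+h_r(\gamma c,\gamma^{-1})\to0$ boundedly in measure. By reversibility, $\int_A\mathbf E_ch_r(c,\gamma_n)\,d\mu_0\to0$ for each fixed $n$. On the other hand, for small $r$,
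$$\mathbf E_ch_r(c,\gamma_n)\ge\mathbf E_c\log\|\gamma_n\|+\log\delta-2nq_\delta(c)\log b.$$
Integrate, divide by $n$, and let $r\to0$, then $n\to\infty$, then $\delta\to0$. This gives $\int_A\lambda\,d\mu_0\le0$, a contradiction. ∎

## 3. Absolute continuity

**Proposition 3.1.** *If $\mu$ has no atoms, then $\mu|_{\mathcal N}\ll\mathrm{vol}$.*

### Step 1: resampling

Consider triples $z=(c,\omega,v)$ with $v=e^u\xi(\omega)$, topologized inside $\mathcal C\times S^{\mathbb N}\times\mathbb R^4$. The measure $\widehat{\mathbf P}=d\mu_0(c)\,d\mathbf P_c(\omega)\,du$ is preserved by
$$Tz=(s_1c,(s_2,s_3,\dots),s_1v).$$
By reversibility, given $Tz=(c,\omega,v)$, the point $z$ equals $(sc,s^{-1}\omega,sv)$ with probability $p(c,s)$. Here $s^{-1}\omega$ denotes concatenation. Thus $T^n$ is inverted by running a fresh walk for $n$ steps.

For $R\ge0$ let
$$D_R=\{z:|v|>e^{-R}\ge|\gamma_nv|\text{ for all }n\ge1\},\qquad D=D_0,\qquad m=\widehat{\mathbf P}|_D.$$
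On $D$ we have $1<|v|\le b$, so $m$ is finite. For $z\in D$, let $N=N_R(z)$ be the last $n$ with $|\gamma_nv|>e^{-R}$, and put $\pi_Rz=T^Nz\in D_R$.

Given $\bar z=(\bar c,\bar\omega,\bar v)\in D_R$, run a fresh walk from $\bar c$, with products $g_k$. Stop at the first time $\tau\geq0$ with $|g_\tau\bar v|>1$. This time is almost surely finite by Lemma 2.3. We obtain a point of $T^{-\tau}\bar z\cap D$, whose law we call $Q_{\bar z}$. The points so obtained are exactly the $\pi_R$-preimages of $\bar z$. Summing over the values of $\tau$ gives the disintegration
$$m=\int_{D_R}Q_{\bar z}\,d\widehat{\mathbf P}(\bar z).\tag{2}$$
Similarly, put $\kappa_0(z)=\sum_{n\ge1}|\gamma_nv|$. A backward orbit visits $D$ at most once, so
$$\int\kappa_0\,dm\le\int_{|v|\le1}|v|\,d\widehat{\mathbf P}=1.\tag{3}$$

The $\sigma$-algebras generated by the $\pi_R$ decrease. By the reverse martingale theorem, for almost every $z$, as $R\to\infty$ through integers:

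* the $(c,v)$-marginal of $Q_{\pi_Rz}$ converges weakly to a probability measure $m_z$;
* $Q_{\pi_Rz}(\kappa_0)$ converges to a finite number $\kappa(z)$.

Call such $z$ *generic*. For any $R$, both $m_z$ and $\kappa(z)$ depend only on $\pi_Rz$.

### Step 2: tangent circles

Put $V_t(c,\omega,v)=(c+tv,\omega,v)$. For $F\in C_c^\infty(\mathbb R^4\times\mathbb R^4)$ let $\partial F(c,v)=\frac d{dt}F(c+tv,v)|_{t=0}$. If $y$ and $V_ty$ are generic and $|F|\le1$, then
$$|m_{V_ty}(F)-m_y(F\circ V_t)|\le2C_0|t|\,\kappa(y).\tag{4}$$

Indeed, $\pi_R$ commutes with $V_t$. Couple the walks defining $Q_{\pi_Ry}$ and $Q_{V_t\pi_Ry}$. While they agree, their positions differ by $tg_k\bar v$ and their stopping rules coincide. They therefore disagree before stopping with probability at most $C_0|t|\,Q_{\pi_Ry}(\kappa_0)$. Let $R\to\infty$.

### Step 3: the drift

We claim that, for $F$ as above,
$$|m_z(\partial F)|\le2C_0\kappa(z)\quad\text{for almost every }z.\tag{5}$$
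Suppose instead that $A=\{z:|m_z(\partial F)|\ge2C_0\kappa(z)+\eta\}$ has positive measure for some $\eta>0$. We will find, for arbitrarily small $t\ne0$, generic points $y\in A$ and $V_ty$ with $m_y=m_{V_ty}$. This contradicts (4) and Taylor's formula.

Given $0<r<\varepsilon$, define $R$ by $re^{2R}=\varepsilon$. Make the following random choices.

* Choose $c$ with law $\mu_0$ and $c'=c+w$ with law $\mu_{c,r}$. Discard the outcome if $c'\notin\mathcal N$ or $\varphi(c')<\varphi(c)/2$. By Besicovitch's differentiation theorem, this has probability $o(1)$ as $r\to0$.
* Run coupled walks $\omega,\omega'$ from $c,c'$. Choose $u$ uniformly in $(0,\log b]$. Put $v=e^u\xi(\omega)$, $v'=e^u\xi(\omega')$, $z=(c,\omega,v)$ and $z'=(c',\omega',v')$.
* If $z\in D$, draw $y$ from $Q_{\pi_Rz}$, using a second walk $(g_k)$. If $z'\in D$, draw $y'$ from $Q_{\pi_Rz'}$. Couple these second walks when both are defined.

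Let $z^\sharp\in D$ be $\pi_Rz$ with its vector multiplied by $e^R$.

Covering $B(c',r)$ by boundedly many sets of diameter less than $r$ shows that $\int_{B(c',r)}\mu(B(c,r))^{-1}d\mu(c)$ is bounded. So the law of $c'$ is at most a constant times $\mu_0$. By (2), the laws on $D$ of $z,z',y,y',z^\sharp$ are all at most $Cm$, with $C$ independent of $r$ and $\varepsilon$.

Apply Lemma 2.4 to a set of $c$ on which the conditional probability of $z\in A$ is bounded below. We obtain $\theta>0$, independent of $\varepsilon$, such that the event
$$z\in A,\qquad r/2\le|w|\le r$$
has probability at least $\theta$ along a sequence $r\to0$. We work in this event and remove four further events, each of probability less than $\theta/5$.

**(i) A compact set.** By Lusin's theorem, choose a compact set $K$ of generic points, of nearly full measure, on which $m_z$ and $\kappa(z)$ are continuous. We also require, for some $\eta_1>0$, that on $K$
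$$|v|\ge1+\eta_1,\qquad\sup_{n\ge1}|\gamma_nv|\le1-\eta_1.\tag{6}$$
We may assume that those of $z,z',y,y',z^\sharp$ which are defined and lie in $D$ belong to $K$.

**(ii) Norms.** Put $\bar v=\gamma_Nv$ and $\bar w=\gamma_Nw$. For a small $\delta$, independent of $\varepsilon$, we may assume
$$|\bar w|\ge\delta\|\gamma_N\||w|,\qquad|v|\ge\delta\|\gamma_N\||\bar v|.$$
Both follow from Lemma 2.3. For the second, (2) says that, given $\pi_Rz$, the element $\gamma_N^{-1}$ is the product of a stopped walk from $c_N$.

Hence $\|\gamma_N\|\asymp e^R$, $|\bar v|\asymp e^{-R}$ and $|\bar w|\asymp\varepsilon e^{-R}$, with constants independent of $r$ and $\varepsilon$. In particular $\bar w\in\mathcal V_{c_N}$ for small $r$. Applying Lemma 2.3 to the second walk, we may also assume that $|g_k\bar v|\ge\delta\|g_k\||\bar v|$ and $|g_k\bar w|\ge\delta\|g_k\||\bar w|$ for all $k$. Thus
$$|g_k\bar w|\asymp\varepsilon|g_k\bar v|,\qquad\|g_k\|=O(e^R)\qquad(k\le\tau).\tag{7}$$

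**(iii) The first walks.** Let $n_1$ be the first $n$ with $\|\gamma_n\|\ge e^{3R/2}$. By Oseledets' theorem, with probability $1-o(1)$ we have $n_1\le R^2$ and
$$\|\gamma_n\||\gamma_n\xi(\omega)|\le e^{R/10}\ \ (n\le n_1),\qquad|\gamma_n\xi(\omega)|\le e^{-5R/4}\ \ (n\ge n_1).$$
The same holds for $\omega'$. The two words agree up to time $n_1$, except with additional probability at most $C_0R^2re^{3R/2}=o(1)$.

By (1), both $\xi(\omega)$ and $\xi(\omega')$ then lie within $2e^{R/20}/\|\gamma_n\|$ of $\xi_{\gamma_n}$, for every $n\le n_1$. Taking $n=n_1$ gives $|v-v'|=O(e^{R/20-3R/2})$. The identity $|\langle\xi,\eta\rangle|=|\xi-\eta|^2/2$ gives
$$|\langle v-v',\xi_{\gamma_n}\rangle|\le2e^{R/20}|v-v'|/\|\gamma_n\|.$$
So (1) yields $|\gamma_n(v-v')|=o(e^{-R})$ for $n\le n_1$.

Now apply (6) to $z$ and $z^\sharp$. It follows that $z'\in D$ and $N_R(z')=N<n_1$. Thus $\pi_Rz'$ has position $c_N+\bar w$ and vector $\bar v+o(e^{-R})$.

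**(iv) The second walks.** Suppose they agree up to a time $k<\tau$ at which (7) holds. They then disagree at the next step with conditional probability $O(\varepsilon|g_k\bar v|)$. By (3), the total probability of this is $O(\varepsilon)$. So for small $\varepsilon$ we may assume they agree up to time $\tau$. By (7), their vectors differ by $o(1)$ throughout. By (6) for $y$, they stop at the same time.

**Conclusion.** Fix a small $\varepsilon$, and choose a surviving outcome for each small $r$ in our sequence. The words of $y$ and $y'$ share their first $\tau$ letters, and $\tau\to\infty$. Their vectors are $g_\tau\bar v$ and $g_\tau\bar v+o(1)$, and their positions differ by $g_\tau\bar w$. By (1), both $g_\tau\bar v$ and $g_\tau\bar w$ are within $o(1)$ of the line $\mathbb R\xi'_{g_\tau}$.

Along a subsequence, $y$ and $y'$ therefore converge to points $y_\infty$ and $V_ty_\infty$ of $K$, with $|t|\asymp\varepsilon$ by (7). The points $z$ and $z'$ converge to a common point of $K$. Since $m_y=m_z$, $\kappa(y)=\kappa(z)$ and $m_{y'}=m_{z'}$, continuity on $K$ gives $y_\infty\in A$ and $m_{y_\infty}=m_{V_ty_\infty}$. This proves (5).

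### Step 4: the elliptic system

Integrating (5) and using (3) gives $|\int\partial F\,dm|\le2C_0\|F\|_\infty$. Take $F(c,v)=f(c)v_i$, cut off outside $|v|\le b$, where $v_i$ is the $i$-th coordinate. Then
$$\Big|\int df(Z_i)\,d\mu_0\Big|\le C\|f\|_\infty,\qquad Z_i(c)=\int1_D\,v_i\,v\;d\mathbf P_c\,du\ \in c^\perp=T_c\mathcal C.$$
So each vector measure $Z_i\mu_0$ has a finite measure as its divergence. By Lemma 2.2, $Z_1,\dots,Z_4$ span $T_c\mathcal C$ wherever the fibre of $D$ over $c$ has positive measure.

We use the following theorem [DR, Corollary 1.12]. *Suppose $d$ finite vector measures on $\mathbb R^d$ have finite measures as divergences. If a Radon measure is absolutely continuous with respect to the variation of each, and their directions span $\mathbb R^d$ almost everywhere for it, then it is absolutely continuous with respect to Lebesgue measure.*

Applied in charts, this shows that $\mu_0$ is absolutely continuous on the set of $c$ just described. Almost every $T$-orbit starting with $|v|>1$ enters $D$, so the $\Gamma$-translates of that set cover almost all of $\mathcal N$. This proves Proposition 3.1. ∎

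## 4. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* If $\mu$ has an atom, it is a multiple of the counting measure on one orbit, which is closed by local finiteness. Suppose it has none. It suffices to show that $\mu$ is not elementary. For then Lemma 2.1, Proposition 3.1 and ergodicity give $\mu\ll\mathrm{vol}$, with density constant $\mu$-almost everywhere.

We use a variant of an argument of Benjamini and Schramm [BS]. Let $O=\{c:d(o,P_c)\le\ell\}$, a compact set. Call $\gamma$ a *site* of $c$ if $\gamma c\in O$, and place it at the projection of $\gamma^{-1}o$ to $P_c$. Sites are locally finite. For large $\ell$, the hypothesis and ergodicity imply that the sites of almost every $c$ accumulate at three points of $\partial c$.

Invariance of $\mu$ gives the mass transport identity
$$\int_O\sum_{\gamma c\in O}f(c,\gamma)\,d\mu=\int_O\sum_{\gamma c\in O}f(\gamma c,\gamma^{-1})\,d\mu\qquad(f\geq0).$$
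So for any equivariant rule, possibly randomized, the mean mass sent by a site equals the mean mass received.

Suppose an equivariant family $\eta_c$ exists. If $\eta_c$ has no atom of mass at least $1/2$, it has a conformal barycentre in $P_c$. Let every site divide a unit mass equally among the sites nearest this barycentre. These receive infinite mass, which is impossible since $\mu(O)<\infty$.

Otherwise, choose such an atom uniformly at random and put it at $\infty$ in the upper half-plane model of $P_c$. Choose a random dyadic grid on $\mathbb R$ with affine-invariant law, by randomizing its scale and translation. Rank sites by height, breaking ties randomly.

Each grid interval $J$ has a *box* $J\times(0,|J|]$. Call a box *heavy* if it contains infinitely many sites. Call a site *heavy* if it is the top site of a heavy box. If a heavy site is the top of a largest box, let it send unit mass to the top of the parent box. No other mass is sent.

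Every heavy site $x$ receives at least one unit. Indeed, the smallest heavy box topped by $x$ has a heavy child, whose top sends to $x$. If $x$ tops a box with two heavy children, it receives at least two units, one from within each child.

By mass transport, almost surely no box has two heavy children. But sites accumulate at two distinct points of $\mathbb R$. Almost surely these are not grid endpoints and lie in a common grid interval. The smallest such interval has two heavy children, a contradiction. ∎

*Proof of Corollary C.* Let $\Pi$ be the countable set consisting of the non-radial limit points and the tangency points of the discs. If $\mu$ has no atoms, almost every circle contains at most two points of $\Pi$.

If such a circle in $\mathcal C^*$ also had at most two radial points, it would meet $\Lambda$ in a finite set. Each complementary arc would cross a disc, and consecutive discs would be tangent. Two discs have at most one tangency, so the circle would contain three tangency points, a contradiction. Hence Theorem A applies.

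It remains to show that $\mathrm{vol}|_{\mathcal C^*}$ is ergodic. Let $d\in\mathcal C$ bound one of the discs. Its stabilizer is a Fuchsian lattice, by Ahlfors' finiteness theorem. By ergodicity of the geodesic flow, an invariant function on $\{|\langle c,d\rangle|<1\}$, the set of circles crossing $\partial d$, depends only on $\langle c,d\rangle$.

Let $d'$ bound another disc. Each level set of $\langle\cdot,d\rangle$ contains a circle $c\notin\operatorname{span}(d,d')$ crossing $\partial d'$. Near it, $\langle\cdot,d\rangle$ and $\langle\cdot,d'\rangle$ are independent coordinates. So the function is constant on both crossing sets, with the same value. Since $\Lambda$ has zero area, almost every circle in $\mathcal C^*$ crosses some disc. ∎

## 5. Acylindrical groups

From now on $\Gamma$ is acylindrical. Let $\widetilde M_0\subset\mathbb H^3$ be the preimage of a compact core $M_0$, and let $E_i$ be the components of its complement. Each is bounded by a connected surface $\Sigma_i$, on which its stabilizer $\Delta_i$ acts cocompactly. Acylindricity gives $\Delta_i\cap\Delta_j=1$ for $i\ne j$. Let $T_i=\overline{E_i}\cap S^2$, with closure taken in the closed ball.

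**Lemma 5.1.** *The $T_i$ are disjoint non-separating continua whose interiors miss $\Lambda$, and the Euclidean diameters of the $E_i$ tend to zero.*

*Proof.* The closed surface $\Delta_i\backslash\Sigma_i$ divides $\Delta_i\backslash\mathbb H^3$ into $\Delta_i\backslash E_i$ and another part $E'$. A deep horoball preserved by a parabolic of $\Delta_i$ misses $\widetilde M_0$. It therefore lies in some $E_j$, and $j=i$ by acylindricity. So all cusps lie in $\Delta_i\backslash E_i$. In particular, if $\Delta_i\cong\mathbb Z^2$, then $E_i$ is at bounded distance from a horoball.

Otherwise $M$ has infinite volume, and by Bonahon [Bo] the end $E'$ is convex cocompact or degenerate. Suppose it is degenerate. By the covering theorem [C1], the map to $M$ is finite-to-one on a neighbourhood of this end. A smaller product neighbourhood then misses the preimage of $M_0$. Its lift is connected and $\Delta_i$-invariant, and lies in some $E_j$ with $j\ne i$. This is impossible.

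So $E'$ is convex cocompact, and faces a $\Delta_i$-invariant open topological disc $\Omega_i\subset S^2$. Outside a bounded neighbourhood of $\Sigma_i$, the set $E_i$ agrees with the convex hull of $S^2\setminus\Omega_i$. Hence $T_i=S^2\setminus\Omega_i$, and its interior misses $\Lambda$.

The $E_i$ are thus uniformly quasiconvex. They are locally finite, so their diameters tend to zero. A ray to a point of $T_i\cap T_j$ would stay near both $E_i$ and $E_j$, hence near both $\Sigma_i$ and $\Sigma_j$. By cocompactness and the pigeonhole principle, $\Delta_i\cap\Delta_j$ would then be infinite. ∎

Conjugate $\Gamma$ so that $o$ is interior to the convex hull of $\Lambda$. Let $\mathcal K$ be the set of $c$ such that $P_c$ meets a segment $[o,so]$, with $s$ in a fixed finite generating set. This is a compact subset of $\mathcal C^*$. Put $Z_c=\{\gamma^{-1}o:\gamma c\in\mathcal K\}$.

**Proposition 5.2.** *For $c$ in any compact subset of $\mathcal C^*$, the set $Z_c$ accumulates at three uniformly separated points of $\partial c$.*

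*Proof.* We first make two observations.

(a) Given $c\in\mathcal C^*$ and $\zeta_1,\zeta_2\in S^2$, there is an arc $J$ avoiding $\zeta_1,\zeta_2$ and all $T_i$, with endpoints on opposite sides of $\partial c$.

Indeed, by Lemma 5.1 and Moore's decomposition theorem, collapsing each $T_i$ to a point gives a sphere. Neither side of $\partial c$ lies in a single $T_i$, so each has uncountable image. The complement of a countable subset of a sphere is arcwise connected. Finally, the quotient map is a homeomorphism off $\bigcup T_i$.

(b) If an arc $J$ avoids all $T_i$ and has endpoints on opposite sides of $\partial c$, then $Z_c$ accumulates at a point of $J$.

To see this, push $J$ slightly into $\mathbb H^3$. It then meets only $E_i$ of small diameter. Rerouting along the $\Sigma_i$ gives a path in $\widetilde M_0$, arbitrarily close to $J$ and with endpoints close to those of $J$. This path is shadowed, at uniformly bounded hyperbolic distance, by a path made of translates of the segments $[o,so]$. The latter path must cross $P_c$.

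If the proposition failed, there would be $c_j\to c\in\mathcal C^*$ for which the accumulation sets of $Z_{c_j}$ shrink into a pair $\{\zeta_1,\zeta_2\}$. Choose $J$ by (a). For large $j$, observation (b) applied to $c_j$ gives a contradiction. ∎

We record two consequences.

* Every orbit in $\mathcal C^*$ meets $\mathcal K$.
* If $\Gamma c$ is closed in $\mathcal C^*$, its stabilizer $\Gamma_c$ is non-elementary. Indeed, the orbit is discrete by Baire's theorem, so $Z_c$ is a finite union of $\Gamma_c$-orbits. In particular there are only countably many closed orbits.

### Trees

Fix $\varphi\in C_c^\infty(\mathcal C^*)$ with $0\le\varphi\le1$, equal to $1$ on an open neighbourhood $O$ of $\mathcal K$. Now call $\gamma$ a *site* of $c$ if $\gamma c\in\operatorname{supp}\varphi$, and a *full site* if $\gamma c\in O$. Place sites in $P_c$ as in §4. A unit disc contains boundedly many.

By Proposition 5.2 and compactness, there is $\beta>0$ with the following property. For every $\ell$ there is a finite symmetric set $S\ni1$ such that every site $\gamma$ has three full neighbours $s\gamma$, with $s\in S$, at distance at least $\ell$ and in directions at least $\beta$ apart.

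When we arrive at a site along a segment, at least two of its three outgoing segments make an angle of at least $\beta/2$ with that segment. Continuing along two such segments, we grow a trivalent tree from any site.

Fix $\ell$ large relative to $\beta$, and thereby fix $S$. By the standard estimate for broken geodesics, these trees are uniformly quasi-isometrically embedded in $P_c$. Moreover, each branch at the root stays within angle $\beta/10$ of its first edge. We use the walk defined by this $\varphi$ and $S$.

**Lemma 5.3.** *There are $a,C>0$ such that $\mathbf P_c(\log\|\gamma_n\|\le an)\le Ce^{-an}$ whenever $\varphi(c)>0$.*

*Proof.* Let $F$ be a finite set of full sites, and $\partial F$ the set of full sites outside $F$ that are $S$-adjacent to it. From any site of $F$, follow three branches of its tree until they leave $F$. The three exit points span a triangle containing a disc of definite radius at bounded distance from the site. The convex hull of $\partial F$ has area at most $\pi|\partial F|$. Hence $|F|\le C|\partial F|$; compare [BE].

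The walk on sites has vertex weights $\varphi(\gamma c)$ and conductances $\varphi(\gamma c)\varphi(s\gamma c)/|S|$. Every site has a full neighbour. So the preceding inequality shows that the weight of any finite set of sites is at most a constant times the conductance leaving it. By Cheeger's inequality [Wo, Theorem 10.3], there is $\varrho<1$, independent of $c$, with
$$\mathbf P_c(\gamma_n=\gamma)\le\varrho^n\varphi(c)^{-1/2}.$$
Decompose at the first non-identity letter, using $p(c,1)\le1-1/|S|$ and $p(c,s)\le\varphi(sc)$ for $s\neq1$. This gives $\mathbf P_c(\gamma_n=\gamma)\le C\varrho_1^n$ for some $\varrho_1<1$. Finally, at most $Ce^{2R}$ elements of $\Gamma$ satisfy $\log\|\gamma\|\le R$. ∎

Thus $\mathcal N=\{\varphi>0\}$ for every invariant measure. Since the translates of $O$ cover $\mathcal C^*$, Proposition 3.1 gives:
$$\textit{every non-atomic invariant Radon measure on }\mathcal C^*\textit{ is absolutely continuous.}\tag{8}$$

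## 6. Orbit closures: proof of Theorem B(2)

Let $F^*\subset\Gamma\backslash G$ correspond to $\mathcal C^*$. Let $A$ and $U=\{u_t\}$ be the diagonal and unipotent subgroups of $H$. Every circle in $\mathcal C^*$ meets $\Lambda$, by Proposition 5.2. We use two results that [BO] proves for arbitrary Zariski dense discrete groups.

* **[BO, Proposition 6.2], special case.** Let $W\subset F^*$ be compact and $A$-invariant. Suppose there is $k$ such that, for every $x\in W$ and $r>0$, we have $xu_t\in W$ for some $t$ with $r\le|t|\le kr$. Let $X$ be a closed $H$-invariant set meeting $W$ and not containing $F^*$. Then $X\setminus yH$ is closed for some $y\in X\cap W$.
* **[BO, Proposition 3.5].** If distinct elements of an orbit in $\mathcal C^*$ converge to a circle of $\mathcal C^*$ with non-elementary stabilizer, then that orbit is dense in $\mathcal C^*$.

For the first, one takes $y$ in a subset of $X$ that is $U$-minimal relative to $W$. The orbit $yU$ is not periodic, because $yA$ is bounded.

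For each tree of §5, consider the frames tangent to its plane whose geodesic has both endpoints in the tree's limit set. These geodesics stay uniformly close to sites. So the closure $W$ of all these frames in $\Gamma\backslash G$ is a compact $A$-invariant subset of $F^*$. It meets every $H$-orbit in $F^*$. Branches leave each line of a tree at bounded intervals, which gives the return property with a uniform $k$. That property passes to the closure.

Suppose $x\in F^*$ and $\overline{xH}\not\supset F^*$. Choose $X\subset\overline{xH}$ minimal among closed $H$-invariant sets meeting $W$, and take $y$ as above. By minimality, $X\setminus yH$ misses $W$, hence misses $F^*$. So $yH$ is closed in $F^*$, and has non-elementary stabilizer by §5. The second result forces $xH=yH$. ∎

## 7. Ergodicity and equidistribution

**Proposition 7.1.** *$\Gamma$ acts ergodically on $(\mathcal C^*,\mathrm{vol})$.*

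*Proof.* Let $E\subset\mathcal C^*$ be an invariant Borel set. All but countably many orbits are dense. So it suffices to show that $1_E$ is almost everywhere constant on some nonempty open set.

**Good words.** Put $x_k=\gamma_k^{-1}o$. Given $K$, let $\mathcal G$ be the set of words satisfying
$$d(x_k,x_{k+j})\ge aj\quad\text{whenever }j\ge K+\sqrt k.$$
Let $\mathcal G_n$ impose only the conditions with $k+j\le n$. By Lemma 5.3, $\mathbf P_c(\mathcal G)\to1$ as $K\to\infty$, uniformly on $O$. On $\mathcal G_n$ we have, for some $0<a'\le a$,
$$|\xi_{\gamma_n}-\xi_{\gamma_k}|\le C_Ke^{-ak},\qquad|\gamma_k\xi_{\gamma_n}|\le C_Ke^{-a'k}\qquad(k\le n).\tag{9}$$

The first bound follows by summing $|\xi_{\gamma_{j+1}}-\xi_{\gamma_j}|\le C/\|\gamma_j\|$.

For the second, fix an integer $M_1\geq2\log b/a$ and put $n'=\min(n,M_1k)$. The path $x_0,\dots,x_{n'}$ is a quasigeodesic with additive error $O(K+\sqrt k)$. The Morse lemma is linear in this error, as one sees by rescaling the metric. So $x_k$ lies within $O(K+\sqrt k)$ of $[o,x_{n'}]$. Since $\log|\gamma_k\xi|$ is the Busemann function of $\xi$ at $x_k$, we get
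$$\log|\gamma_k\xi_{\gamma_{n'}}|\le-ak+O(K+\sqrt k).$$
If $n'<n$, replacing $\xi_{\gamma_{n'}}$ by $\xi_{\gamma_n}$ costs at most $C_Kb^ke^{-aM_1k}\le C_Kb^{-k}$. This proves (9).

**Integration by parts.** Fix a word of length $n$ in $\mathcal G_n$. Put
$$\xi=\xi_{\gamma_n},\qquad Y(c)=\xi-\langle\xi,c\rangle c,\qquad P(c)=\prod_{k<n}p(\gamma_kc,s_{k+1}).$$
The field $Y$ is tangent to $\mathcal C$, with divergence $-3\langle\xi,c\rangle$. At points of $O$ where $P>0$, (1) gives $|\langle\xi,c\rangle|\le C_Ke^{-an}$. Hence $|\gamma_kY|\le C_Ke^{-a'k}$ by (9). Where $P=0$, its derivative vanishes too.

For $f\in C_c^\infty(O)$ and $h\in C_c^\infty(\mathcal C)$ with $0\le h\le1$, we have
$$\int df(Y)\,h(\gamma_nc)P\,d\mathrm{vol}=-\int f\Big[h(\gamma_nc)\big(\operatorname{div}Y+d\log P(Y)\big)+dh(\gamma_nY)\Big]P\,d\mathrm{vol}.$$
Since $\sum_s|dp(\cdot,s)|$ is bounded,
$$\mathbf E_c\big[1_{\mathcal G_n}|d\log P(Y)|\big]\le C_K\sum_ke^{-a'k}.$$

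Multiply the identity by the coordinate $\xi_i$ and sum over the words in $\mathcal G_n$. As $n\to\infty$, the right side is at most $C_K\|f\|_1+o(1)$ in absolute value. On the left, replace $h(\gamma_nc)$ by $1_E(\gamma_nc)=1_E(c)$. By stationarity, the error is at most $C\|df\|_\infty\|h-1_E\|_{L^1(\varphi\,\mathrm{vol})}$, uniformly in $n$. Letting $n\to\infty$ and then $h\to1_E$ gives
$$\Big|\int_Edf(X_i^K)\,d\mathrm{vol}\Big|\le C_K\|f\|_1,\qquad X_i^K(c)=\mathbf E_c[1_{\mathcal G}\,\xi_i(\omega)\,\xi(\omega)].\tag{10}$$

**Local constancy.** As $K\to\infty$, the fields $X_i^K$ converge uniformly on $O$ to $X_i(c)=\mathbf E_c[\xi_i(\omega)\xi(\omega)]$. By (9), $X_i$ is a uniform limit of finite-time expectations, so it is continuous. By Lemma 2.2, applied to $\mathrm{vol}$, the $X_i$ span the tangent space at some $c_0\in O$.

Choose coordinates near $c_0$ in which $\mathrm{vol}$ is Lebesgue measure. Given $\eta>0$, take $K$ large and then a ball $B_0$ about $c_0$ small. Constant linear combinations of the $X_i^K$ are then within $\eta$ of the coordinate fields on $B_0$. Shrinking $B_0$ and using Poincaré's inequality, (10) gives
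$$\Big|\int_E\partial_jf\Big|\le2\eta\|\nabla f\|_1\qquad(f\in C_c^\infty(B_0)).$$

Nečas' inequality [N] states that $\|u-\bar u\|_{L^2(B)}\le C\|\nabla u\|_{H^{-1}(B)}$ on a ball $B$. Here $\bar u$ is the mean, $H^{-1}$ is dual to the norm $\|\nabla f\|_2$, and $C$ is absolute. So the density $\theta$ of $E$ in any ball $B\subset B_0$ satisfies $\theta(1-\theta)\le C'\eta^2$.

For small $\eta$ this excludes $\theta=1/2$. If both $E$ and its complement had density points in $B_0$, moving a small ball from one to the other would produce $\theta=1/2$. Thus $1_E$ is almost everywhere constant on $B_0$. ∎

With (8), this shows that every non-atomic invariant Radon measure on $\mathcal C^*$ is a multiple of $\mathrm{vol}$. **Theorem B(1) follows.**

*Proof of Theorem B(3).* Normalize the counting measures by $\mu_j(\varphi)=1$. Every compact subset of $\mathcal C^*$ is covered by finitely many translates of $O$, so the $\mu_j$ are locally bounded. It suffices to show that a vague limit $\mu$ has no atoms. We use the blow-up argument that appears in [Mi].

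If $c$ is an atom, its orbit is closed, so $\Gamma_c$ is non-elementary. For large $j$ we have $\mu_j(\{c\})=0$. Choose $r_j\to0$ so slowly that both $\mu_jB(c,r_j^2)$ and $\mu_jB(c,\sqrt{r_j})$ tend to $\mu(\{c\})$. Push $\mu_j|_{B(c,r_j)}$ forward by $c'\mapsto\mathbb R(c'-c)$. Any limit is a nonzero finite $\Gamma_c$-invariant measure on $\mathbb P(c^\perp)$. This contradicts Furstenberg's lemma, since $\Gamma_c$ is unbounded and strongly irreducible on $c^\perp$. ∎

## 8. Arithmeticity

### A measure on the limit set

Let $\mathcal P$ be the space of triples $(\xi,\eta,C)$, where $C$ is an unoriented circle through $\xi\ne\eta$. A measure $\nu$ on $\Lambda$ gives $\mathcal P$ the measure class $\nu\times\nu\times\text{Lebesgue}$.

**Lemma 8.1.** *There is a quasi-invariant probability measure $\nu$ on $\Lambda$, of exact dimension greater than $1$, for which $\Gamma$ acts ergodically on $\mathcal P$.*

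*Proof.* Suppose $\Gamma$ is geometrically finite. The set $\Lambda$ is connected and is not a circle, so $\dim\Lambda>1$ by [BJ]. Take the Patterson–Sullivan measure. It has exact dimension $\dim\Lambda$ by [SV], and ergodicity on $\mathcal P$ follows from mixing of the frame flow [Wi].

Otherwise the critical exponent is $2$, by [Bo, C2]. So there are arbitrarily large $R$ for which $\Gamma_R=\{\gamma:d(o,\gamma o)\le R\}$ has at least $e^{1.9R}$ elements. Consider the random walk with independent uniform steps in $\Gamma_R$.

If $\mathsf b$ is a Busemann function, the mean of $e^{-\mathsf b}$ over a sphere of radius $t$ is $t/\sinh t$ times its central value. Schur's test with this function bounds the spectral radius of the walk by $\varrho=CRe^R/|\Gamma_R|$. The entropy is at least $-2\log\varrho\geq1.8R-o(R)$ by [Av], and the drift is at most $R$. The harmonic measure $\nu$ has exact dimension equal to entropy divided by drift [T]. This exceeds $1$ for large $R$.

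Since $\mathrm{SO}(2)$ is connected, the stationary measure on the unit tangent bundle $T^1S^2$ is unique [GR]. It is therefore ergodic and equal to $\nu\times\text{Lebesgue}$. An invariant function $f$ on $\mathcal P$, regarded as a function on $S^2\times T^1S^2$, gives an invariant function $f(\xi(\omega),x)$ of the associated ergodic skew product. So $f$ is constant. ∎

Write $C(\xi,\eta,\zeta)$ for the circle through three points.

**Lemma 8.2.** *(a) The law of $C$ on $\mathcal P$ is absolutely continuous and concentrated on $\mathcal C^*/\pm$.*

*(b) The law of $(\xi,\eta,C(\xi,\eta,\zeta))$ under $\nu^3$ is absolutely continuous with respect to the measure class on $\mathcal P$.*

*Proof.* The measure $\nu$ is a countable sum of measures of finite $s$-energy, for some $1<s<2$. Such a measure has absolutely continuous projection to almost every line [Ma, Theorem 9.7].

Send $\xi$ to $\infty$. Projection in the plane shows that, given $\xi$, the law of $C$ is absolutely continuous among circles through $\xi$. These are the sections $\{x\cdot n=\xi\cdot n\}$ of the round sphere in $\mathbb R^3$. Projection in $\mathbb R^3$ shows that $\xi\cdot n$ has absolutely continuous law for almost every $n$. Only its two extreme values give non-separating circles. This proves (a).

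Orponen [Or] shows that a compactly supported planar measure of finite $s$-energy has absolutely continuous radial projection from every point off its support, outside a set of dimension at most $2-s$. Such a set is $\nu$-null. Apply this, with $\xi=\infty$, to the restrictions of the pieces of $\nu$ to small discs. This proves (b). ∎

**Lemma 8.3.** *Let $\alpha,\alpha'$ be probability measures on Euclidean spaces that vanish on proper algebraic subsets. Suppose a measurable function $f(x,y)$ is almost everywhere rational in $x$ for almost every $y$, and almost everywhere rational of bounded degree in $y$ for almost every $x$. Then $f$ agrees almost everywhere with a rational function.*

*Proof.* Let $m_i(y)$ be the monomials up to that degree, and put $v(x,y)=(m_i(y),m_i(y)f(x,y))_i$. For almost every $x$, the essential span of $v(x,\cdot)$ is a proper subspace. For a typical independent sequence $y_j$, this span is generated by the $v(x,y_j)$ for almost every $x$, and each $v(\cdot,y_j)$ is rational.

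These vectors therefore span a proper subspace over the field $\mathbb R(x)$. A nonzero polynomial covector annihilating them gives a relation $P(x,y)+Q(x,y)f(x,y)=0$ almost everywhere, with $(P,Q)\ne0$. Necessarily $Q\neq0$. ∎

### Superrigidity

Assume now that there are infinitely many closed orbits in $\mathcal C^*$. Let $k$ be the finitely generated field of matrix entries of $\Gamma$. Let $\sigma:k\to F$ be an embedding, where $F$ is $\mathbb C$ or a $p$-adic field. Applying $\sigma$ to entries gives a Zariski dense representation $\rho:\Gamma\to L$, where $L$ is the special orthogonal group of the Lorentz form over $F$.

**Proposition 8.4.** *If $\rho(\Gamma)$ is unbounded, then $F=\mathbb C$ and $\operatorname{tr}\rho(\gamma)=\chi(\gamma)\operatorname{tr}\gamma$ for a character $\chi:\Gamma\to\{\pm1\}$.*

The first step below follows [BFMS] and [Mi]. The second uses the centralizer argument of Margulis and Zimmer [Z], in the form given by Bader and Furman [BF].

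*Proof.* **An equivariant map.** If $\Gamma c$ is closed, the space of $\Gamma_c$-fixed vectors is exactly $\mathbb Rc$. This line is therefore defined over $k$, and $\sigma$ sends it to a point of $\mathbb P^3(F)$. Lift the measures $\mu_j$ of §7 to the graphs of this equivariant assignment, and take a vague limit. By Theorem B(3), its disintegration is a $\mathrm{vol}$-measurable equivariant map
$$\Psi:\mathcal C^*\to\operatorname{Prob}(\mathbb P^3(F)).$$
Average so that $\Psi(c)=\Psi(-c)$. By Lemma 8.2(a), we may regard $\Psi$ as a map on $\mathcal P$.

When $F=\mathbb C$, we regard $L$ as a real algebraic group. By [Z, §3.2], $L$-orbits in $\operatorname{Prob}(\mathbb P^3(F))$ are locally closed. Each stabilizer is compact or preserves a finite union of proper subspaces, and stabilizers are real algebraic when $F=\mathbb C$. By ergodicity, $\Psi$ takes values in one orbit $L/L_1$.

When $F$ is $p$-adic, enlarge $L_1$ to a compact open subgroup or a proper algebraic subgroup. In every case, no conjugate of $L_1$ contains $\rho(\Gamma)$. By Lemma 8.2(b),
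$$\Theta(\xi,\eta,\zeta)=\Psi(C(\xi,\eta,\zeta))\in L/L_1$$
is defined $\nu^3$-almost everywhere. It is symmetric and equivariant.

**Rotating the circle.** The group $\mathbb T=\mathbb R/\pi\mathbb Z$ acts on $\mathcal P$ by rotating $C$ about $\xi$ and $\eta$. This action commutes with $\Gamma$.

If $L_1$ is compact open, then $L/L_1$ is countable. For small $\theta$, the invariant set $\{x:\Psi(\theta x)=\Psi(x)\}$ has positive measure, so it is conull. Thus $\Psi$ is $\mathbb T$-invariant.

If $L_1$ is algebraic, choose an equivariant map $f:\mathcal P\to L/L'$ with $L'$ algebraic and minimal. Any other equivariant map $f_1$ to an algebraic coset space factors through $f$. Indeed, $(f,f_1)$ takes values in one $L$-orbit by ergodicity, and minimality applies to its stabilizer.

Hence $\Psi$ factors through $f$, and $f(\theta x)=f(x)\tau(\theta)$ for a measurable, hence continuous, homomorphism $\tau:\mathbb T\to N_L(L')/L'$. If $F$ is $p$-adic, $\tau$ is trivial. If $F=\mathbb C$, its matrix entries are trigonometric polynomials.

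In the $p$-adic case, Lemma 8.2(b) now shows that $\Theta$ is independent of $\zeta$. By symmetry it is constant. So $\rho(\Gamma)$ fixes a point of $L/L_1$, a contradiction.

Thus $F=\mathbb C$. Embed $L/L_1$ equivariantly in a real projective space. On almost every pencil of circles, $\Psi$ is a rational function of $\tan\theta$ of bounded degree. By Lemma 8.2(b), $\Theta$ is rational of bounded degree in the real coordinates of $\zeta$. By symmetry this holds in each variable. Applying Lemma 8.3 twice, in an affine chart containing almost all values, shows that $\Theta$ is rational.

**Extending $\rho$.** Let $J$ be the real Zariski closure of the graph of $\rho$. Then $\Theta(gx)=l\,\Theta(x)$ for $(g,l)\in J$. So $J_0=\{l:(1,l)\in J\}$ preserves a probability measure on $\mathbb P^3(\mathbb C)$.

The real Zariski closure of $\rho(\Gamma)$ normalizes $J_0$. It is semisimple, because its Lie algebra spans $\mathfrak{so}_4(\mathbb C)=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ over $\mathbb C$. A noncompact simple factor of $J_0$ would fix the support of the measure pointwise, by Furstenberg's lemma. Its Lie algebra would span a nonzero ideal preserving a line in $\mathbb C^2\otimes\mathbb C^2$. There is no such ideal, so $J_0$ is compact.

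Consequently $J^\circ$ is generated by $J_0^\circ$ and the graph of a continuous homomorphism $\tilde\rho:\mathrm{SL}_2(\mathbb C)\to L$ commuting with $J_0^\circ$. Since $\rho$ is unbounded, $\tilde\rho$ is nontrivial.

If $\tilde\rho$ were trivial in one $\mathrm{SL}_2$ factor, then $\rho(\gamma)$ would have no eigenvalue of modulus one for loxodromic $\gamma$. But loxodromic elements of the groups $\Gamma_c$ have eigenvalue $1$. So both components of $\tilde\rho$ are nontrivial, and $J_0^\circ=1$. By Zariski density, one component is holomorphic and the other antiholomorphic. Thus $\tilde\rho$ is equivalent to the standard representation of $G$.

Finally, $(\gamma,\rho(\gamma))$ normalizes $J^\circ$. Schur's lemma gives $\rho(\gamma)=\pm\tilde\rho(\gamma)$. ∎

### Proof of Theorem B(4)

Any element of $k$ that is not an algebraic integer has absolute value greater than one under some $p$-adic embedding of $k$. By Proposition 8.4, all traces of $\Gamma$ are therefore algebraic integers.

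Let $\Gamma'$ be the finite-index normal subgroup generated by squares, and let $k_0=\mathbb Q(\operatorname{tr}\Gamma')$. As an algebraic subfield of $k$, it is a number field. Extend any non-identity embedding $k_0\to\mathbb C$ to $k$. By Proposition 8.4, the resulting representation is bounded, so its traces are real. Hence $k_0$ is totally real.

By Burnside's theorem and the trace pairing, $k_0[\Gamma']$ is a $k_0$-form of $M_4(\mathbb R)$, and $\mathcal R=\mathcal O_{k_0}[\Gamma']$ is an order in it. Both are preserved by the Lorentz adjoint. The equations $g^*g=1$ and $\det g=1$ define a $k_0$-form of $\mathrm{SO}(3,1)$. It is compact at every non-identity real place, since $\Gamma'$ is bounded and Zariski dense there.

By the Borel–Harish-Chandra theorem, $\mathcal R\cap G$ is an arithmetic lattice. Its normalizer is also an arithmetic lattice, and contains $\Gamma$.

By tameness [Bo] and the covering theorem [C1], $\Gamma$ is then geometrically finite or a virtual fibre group. The latter has an interval bundle as compact core, so it is not acylindrical.

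Conversely, suppose $\Gamma$ lies in an arithmetic lattice $\Gamma_0$ and $\Gamma c$ is closed in $\mathcal C^*$. Since $\Gamma_c$ is non-elementary, $(\Gamma_0)_c$ is a lattice in $G_c$, as in [BO, §12.1]. The same holds for $gc$, for every $g$ in the commensurator of $\Gamma_0$, which is dense in $G$. So circles with closed discrete orbits are dense in $\mathcal C^*$, and they form infinitely many orbits. ∎

## References

[Av] A. Avez, Croissance des groupes de type fini et fonctions harmoniques, Lecture Notes in Math. 532 (1976).

[BE] I. Benjamini, R. Eldan, Convex hulls in the hyperbolic space, *Geom. Dedicata* 160 (2012).

[BF] U. Bader, A. Furman, An extension of Margulis's superrigidity theorem, in *Dynamics, Geometry, Number Theory*, Chicago, 2022.

[BFMS] U. Bader, D. Fisher, N. Miller, M. Stover, Arithmeticity, superrigidity, and totally geodesic submanifolds, *Ann. of Math.* 193 (2021).

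[BJ] C. Bishop, P. Jones, Hausdorff dimension and Kleinian groups, *Acta Math.* 179 (1997).

[BO] Y. Benoist, H. Oh, Geodesic planes in geometrically finite acylindrical 3-manifolds, *Ergodic Theory Dynam. Systems* 42 (2022); arXiv:1802.04423.

[Bo] F. Bonahon, Bouts des variétés hyperboliques de dimension 3, *Ann. of Math.* 124 (1986).

[BQ] Y. Benoist, J.-F. Quint, Mesures stationnaires et fermés invariants des espaces homogènes, *Ann. of Math.* 174 (2011).

[BS] I. Benjamini, O. Schramm, Recurrence of distributional limits of finite planar graphs, *Electron. J. Probab.* 6 (2001).

[C1] R. Canary, A covering theorem for hyperbolic 3-manifolds and its applications, *Topology* 35 (1996).

[C2] R. Canary, On the Laplacian and the geometry of hyperbolic 3-manifolds, *J. Differential Geom.* 36 (1992).

[DR] G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications, *Ann. of Math.* 184 (2016).

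[GR] Y. Guivarc'h, A. Raugi, Actions of large semigroups and random walks on isometric extensions of boundaries, *Ann. Sci. ENS* 40 (2007).

[L] F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, Lecture Notes in Math. 1186 (1986).

[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge, 1995.

[Mi] N. Miller, Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds, arXiv:2610.23594.

[Mj] M. Mj, Planes in degenerate 3-manifolds, arXiv:1604.01976.

[MM] G. Margulis, A. Mohammadi, Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces, *Ergodic Theory Dynam. Systems* 42 (2022).

[MMO] C. McMullen, A. Mohammadi, H. Oh, Geodesic planes in hyperbolic 3-manifolds, *Invent. Math.* 209 (2017); Geodesic planes in the convex core of an acylindrical 3-manifold, *Duke Math. J.* 171 (2022).

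[MS] S. Mozes, N. Shah, On the space of ergodic invariant measures of unipotent flows, *Ergodic Theory Dynam. Systems* 15 (1995).

[N] J. Nečas, Sur les normes équivalentes dans $W^k_p(\Omega)$ et sur la coercivité des formes formellement positives, Presses Univ. Montréal, 1966.

[Oh] H. Oh, Dynamics for discrete subgroups of $\mathrm{SL}_2(\mathbb C)$, arXiv:1909.02922.

[Or] T. Orponen, On the dimension and smoothness of radial projections, *Anal. PDE* 12 (2019).

[R] M. Ratner, On Raghunathan's measure conjecture, *Ann. of Math.* 134 (1991); Raghunathan's topological conjecture and distributions of unipotent flows, *Duke Math. J.* 63 (1991).

[Sh] N. Shah, Closures of totally geodesic immersions in manifolds of constant negative curvature, in *Group Theory from a Geometrical Viewpoint*, 1991.

[SV] B. Stratmann, S. Velani, The Patterson measure for geometrically finite groups with parabolic elements, new and old, *Proc. London Math. Soc.* 71 (1995).

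[T] R. Tanaka, Dimension of harmonic measures in hyperbolic spaces, *Ergodic Theory Dynam. Systems* 39 (2019).

[Wi] D. Winter, Mixing of frame flow for rank one locally symmetric spaces and measure classification, *Israel J. Math.* 210 (2015).

[Wo] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge, 2000.

[Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
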